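\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\zd}{\Z^d}
\newcommand{\cF}{\mathcal F}
\newcommand{\ov}{\overline}
\newcommand{\tP}{\widetilde P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\preg}{p_{\rm reg}}
\newenvironment{pf}[1][Proof]{\par\smallskip\noindent{\bf #1:} }{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\large\bf The Sharp Phase Transition for the Growth Rate\\ of Linear Stochastic Evolutions}

\medskip
Claude. Autonomous unpublished manuscript
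\end{center}

\begin{abstract}
Linear stochastic evolutions on $\zd$ include oriented site and bond percolation, directed polymers and discrete-time contact path processes. Yoshida gave sufficient conditions for their total population to grow at the rate of its mean, and others for it to grow more slowly. We prove a necessary and sufficient condition, in every dimension and assuming only a first moment. Leave aside the voter model, and sum over the sites the $(1+2/d)$-th moments of the normalized population. If this sum never exceeds one, the normalized total population is uniformly integrable, with a tail bound that is optimal for $d\ge3$. If it exceeds one at some time, the normalized total population decays exponentially. A process and its dual are in the same phase. For nearest-neighbor oriented percolation in every dimension $d\ge3$, we deduce the existence of the intermediate phase conjectured by Lacoin.
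\end{abstract}

{\small\noindent
AMS subject classification: Primary 60K35; secondary 60K37, 82B26.\\
Key words and phrases: linear stochastic evolutions, sharp phase transition, regular growth, slow growth, oriented percolation, directed polymers.

\tableofcontents}

\section{Introduction}

Our notation follows \cite{Yos08}. Thus $\N=\{0,1,\dots\}$, $\N^*=\N\setminus\{0\}$, and $|\cdot|$ is the $\ell^1$-norm, both on $\R^d$ and on $\R^{\zd}$. The expectation of $X$ under $P$ is $P[X]$, and $P[X:E]=P[X\one_E]$. Convolution on $\zd$ is denoted by $*$. Constants $c,C\in(0,\infty)$ may change from line to line.

\subsection{Oriented percolation}

We begin with an example. In {\it oriented site percolation} (OSP), the points of $\N^*\times\zd$ are independently open with probability $p\in(0,1]$. In {\it oriented bond percolation} (OBP), the same is true of the bonds from $(t-1,x)$ to $(t,y)$ with $|x-y|=1$. In either model, let $N_{t,y}$ count the open oriented nearest-neighbor paths from $(0,0)$ to $(t,y)$. Then $|\ov N_t|=(2dp)^{-t}\sum_yN_{t,y}$ is a martingale, and we call its limit $|\ov N_\infty|$.

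Let $p_c$ be the threshold for the existence of an infinite open path. For $d\ge3$ there is also an explicit $p_2<1$ such that the martingale is bounded in $L^2$ exactly when $p>p_2$ \cite[Section 2.2]{Yos08}. Our results describe what happens between the two.

\begin{theorem}\label{T:op}
Consider OSP or OBP with $d\ge3$. There is a number $\preg$ with
$$p_c<\preg<p_2$$
such that the following hold.
\begin{description}
\item[a)] If $p\ge\preg$, then $P[|\ov N_\infty|]=1$ and $P(\sup_t|\ov N_t|>u)\le Cu^{-1-2/d}$ for $u>0$.
\item[b)] If $p<\preg$, then $|\ov N_t|=O(e^{-ct})$ a.s., with a non-random $c>0$.
\end{description}
\end{theorem}

So for $p_c<p<\preg$ there is percolation, but the number of open paths is exponentially smaller than its mean. Lacoin \cite{Lac12} proved that such an interval exists for sufficiently spread-out bond percolation with $d\ge5$, and conjectured that it exists for all lattice models with $d\ge3$. He also conjectured that the thresholds for a positive limit and for exponential decay coincide, and left open the behavior at the threshold. Theorem \ref{T:op} settles these three questions for the nearest-neighbor models.

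\subsection{The linear stochastic evolution}

Let $A_t=(A_{t,x,y})_{x,y\in\zd}$, $t\in\N^*$, be i.i.d.\ random matrices, and let $\cF_t$ be generated by $A_1,\dots,A_t$. Put $a_y=P[A_{1,0,y}]$. We assume:
\begin{align}
&\text{the entries of $A_1$ are non-negative and integrable;}\label{A1}\\
&\text{the columns $A_{1,\cdot,y}$, $y\in\zd$, are independent;}\label{A2}\\
&\text{for some $r\in\N^*$, $A_{1,x,y}=0$ whenever $|x-y|>r$;}\label{A3}\\
&\text{$(A_{1,x+z,y+z})_{x,y}$ has the law of $A_1$ for each $z\in\zd$;}\label{A4}\\
&\text{the set $\{x\;;\;\textstyle\sum_ya_ya_{x+y}\ne0\}$ spans $\R^d$.}\label{A5}
\end{align}
These are the standing assumptions of \cite{Yos08}, except that square integrability is not required. The {\it linear stochastic evolution} and its {\it dual process} are the row and column vectors
$$N_t=\delta_0A_1\cdots A_t,\qquad M_t=A_t\cdots A_1\delta_0 .$$
Other finitely supported initial states reduce to $\delta_0$ by linearity. We set $\ov N_t=|a|^{-t}N_t$ and $\ov M_t=|a|^{-t}M_t$. Both $|\ov N_t|$ and $|\ov M_t|$ are martingales of mean one. A process is in the {\it regular growth phase} if the limit of its martingale has mean one, and in the {\it slow growth phase} if the limit vanishes a.s.

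The examples in \cite[Section 1.2]{Yos08} include OSP, OBP, the binary contact path process, and directed polymers in random environment (DPRE). The last of these is given by $A_{t,x,y}=(2d)^{-1}\one_{\{|x-y|=1\}}e^{\beta\eta_{t,y}}$ with i.i.d.\ $\eta_{t,y}$.

One family needs separate treatment. We say that the model is of {\it voter type} if, a.s., each column has exactly one non-zero entry and this entry equals $|a|$. In that case $N_t$ dies out, whereas $|\ov M_t|\equiv1$ (Lemma \ref{L:voter}).

The phase turns out to be determined by
\begin{equation}\label{Phi}
\Phi_t(q)=\sum_{y\in\zd}P\big[\ov N_{t,y}^{\,q}\big]\in(0,\infty],\qquad q>0.
\end{equation}

\begin{theorem}\label{T:main}
Let $d\ge1$, assume \eqref{A1}--\eqref{A5}, and suppose that the model is not of voter type.
\begin{description}
\item[a)] If $\Phi_t(1+\frac2d)\le1$ for all $t\in\N^*$, then the growth is regular, and
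$$P\Big(\sup_t|\ov N_t|>u\Big)\le Cu^{-\min\{2,\,1+2/d\}}\qquad\text{for all }u>0.$$
\item[b)] If $\Phi_t(1+\frac2d)>1$ for some $t\in\N^*$, then for every $h\in(0,1)$ there are $c,C$ such that
$$P\big[|\ov N_t|^h\big]\le Ce^{-ct}\qquad\text{for all }t\in\N.$$
In particular, $|\ov N_t|$ decays a.s.\ at a non-random exponential rate.
\end{description}
Under the same hypotheses, the conclusions also hold with $\ov M_t$ in place of $\ov N_t$.
\end{theorem}

Together with the extinction of the voter type, this shows that {\it slow growth always implies almost sure exponential decay}.

In two situations the criterion can be read off from the law of one column. When the entries are square integrable, put
\begin{equation}\label{kappa}
\widehat A(\theta)=\frac1{|a|}\sum_xA_{1,x,0}e^{{\bf i}x\cdot\theta},\qquad
\kappa=\int_{[-\pi,\pi]^d}\frac{P[|\widehat A(\theta)|^2]-|P[\widehat A(\theta)]|^2}{1-|P[\widehat A(\theta)]|^2}\,\frac{d\theta}{(2\pi)^d}.
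\end{equation}
We shall see that $|\ov N_t|$ is bounded in $L^2$ if and only if $\kappa<1$.

\begin{theorem}\label{T:explicit}
Make the assumptions of Theorem \ref{T:main}.
\begin{description}
\item[a)] For $d=1,2$, the growth is regular if and only if $\sum_xA_{1,x,0}$ is a.s.\ constant.
\item[b)] For $d\ge3$, if the entries are square integrable and $\kappa=1$, then the growth is regular, and $|\ov N_t|$ and $|\ov M_t|$ are bounded in $L^q$ for every $q<2$.
\end{description}
\end{theorem}

\noindent{\bf Remarks: 1)} In \cite{Yos08}, regular growth is proved under $L^2$-boundedness (Lemma 2.1.1 there). Exponential decay is proved when the derivative of $\Phi_1$ at $1$ is positive (Theorem 3.1.1), which forces $\Phi_1(1+2/d)>1$. For $d=1,2$, slow growth is proved under a third moment and a covariance condition, with an exponential rate only for $d=1$ (Theorem 3.2.1). Theorem \ref{T:main} closes the gap between these conditions.

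\noindent{\bf 2)} For $d\ge3$ the tail exponent in Theorem \ref{T:main} a) cannot be increased. Indeed, for DPRE with a bounded environment at a finite critical $\beta$, the tail is of exact order $u^{-1-2/d}$ \cite{JL24a,JL24b}.

\medskip
The closest earlier work concerns DPRE, where the two phases are called weak and strong disorder. Exponential decay was proved by Comets and Vargas \cite{CV06} for $d=1$ and by Lacoin \cite{Lac10} for $d=2$. Bertin \cite{Ber09} carried the latter result over to oriented percolation (see the account in \cite{Lac12}). For $d\ge3$, Junk and Lacoin proved that strong disorder implies exponential decay, first for environments bounded above \cite{JL24a}, and then for environments with all exponential moments \cite{JL25}. The exponent $1+2/d$ was found by Junk \cite{Jun22}, and the tail of the limit was determined in \cite{JL24b}. For such polymers, Theorem \ref{T:main} is essentially contained in these papers. A continuous-space counterpart has recently been obtained by Hong, Xiong and Xu \cite{HXX26}.

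The results of Junk and Lacoin are stated for strictly positive weights attached to sites, with moments of all orders. At the $L^2$ threshold they rely on the theory of the random walk pinning model \cite{BS10,BT10}. Theorem \ref{T:main} allows an arbitrary law for a column, including zero entries, bond disorder and infinite variance. The last of these is new for DPRE as well. Our proof does not use pinning results. On the other hand, \cite{JL25} allows walks of unbounded range, which we do not treat.

We borrow several ideas. The description of the size-biased law by a spine is due, for polymers, to Birkner \cite{Bir04}. The passage from a finite-time inequality to exponential decay is as in \cite{CV06,Lac12}. From \cite{JL24a} we take two ideas. One is to search along the spine for a short stretch of very large weight. The other, which has its roots in \cite{CH06}, is that when the second moment grows exponentially, a large total population forces a large population at a single site. What we add is a stopping-time argument that gives the exact exponent (Lemma \ref{L:key}), a truncation that needs no second moment (Proposition \ref{P:super}), and a second use of Lemma \ref{L:key}, with two spines, which handles $\kappa=1$ (Proposition \ref{P:crit}).

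Section \ref{S:reg} treats regular growth and Section \ref{S:slow} slow growth. The dual process and oriented percolation are discussed in Section \ref{S:dual}.

\subsection{Some basic properties}\label{S:basic}

From now on we replace $A_t$ by $A_t/|a|$. Thus $|a|=1$ and the bars can be dropped. We write $Z_{s,t}=A_{s+1}\cdots A_t$.

The row $x$ of $Z_{0,T}$ involves only columns of $A_1,\dots,A_T$ within distance $rT$ of $x$. Hence, for each $T\in\N^*$,
\begin{equation}\label{I}
\text{rows of $Z_{0,T}$ at mutual distances greater than $2rT$ are independent.}
\end{equation}
The rest of this subsection makes no use of \eqref{A2}.

\begin{lemma}\label{L:Phi}
Let $q>1$.
\begin{description}
\item[a)] $\Phi_{s+t}(q)\ge\Phi_s(q)\Phi_t(q)$. In particular, if $\Phi_t(q)$ is bounded by a polynomial in $t$, then $\Phi_t(q)\le1$ for all $t$.
\item[b)] If $\Phi_t(q)>1$, then $\Phi_t(q')>1$ for all $q'>q$, and also for some $q'\in(1,q)$.
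\end{description}
\end{lemma}
\begin{pf}
For a), apply the superadditivity of $z\mapsto z^q$ to $N_{s+t,y}=\sum_xN_{s,x}Z_{s,s+t}(x,y)$. For b), use $\Phi_t(1)=1$ and H\"older's inequality when $q'>q$, and Fatou's lemma as $q'\nearrow q$.
\end{pf}

We next introduce the spine. Under $\tP$, let $\omega_t=(j_t,A'_t)$, $t\in\N^*$, be i.i.d., with
$$\tP(j_1=j,\ A_1'\in\cdot\,)=P[A_{1,0,j}:A_1\in\cdot\,].$$
Put $X_t=j_1+\dots+j_t$ and $A_{t,x,y}=A'_{t,x-X_{t-1},y-X_{t-1}}$. Then $X$ is a random walk with step distribution $a$. For a path $\bx=(x_0,\dots,x_t)$ with $x_0=0$, let $A(\bx)=\prod_{s=1}^tA_{s,x_{s-1},x_s}$. By \eqref{A4} and independence in time, for every $F\ge0$,
\begin{equation}\label{spine}
\tP[F(A_1,\dots,A_t;X_0,\dots,X_t)]=\sum_{\bx}P[A(\bx)F(A_1,\dots,A_t;\bx)].
\end{equation}
Define
$$Y_{s,t}=Z_{s,t}(X_s,X_t),\qquad Y_t=Y_{0,t}=N_{t,X_t}.$$
Then $Y_{s,t}$ is a.s.\ positive, it is a fixed function of $(\omega_{s+1},\dots,\omega_t)$, and $Y_{s,u}\ge Y_{s,t}Y_{t,u}$. By \eqref{spine},
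\begin{equation}\label{PhiY}
\tP[Y_t^{q-1}]=\Phi_t(q)\quad(q>0),\qquad \tP[Y_t^{-1}:X_t=y]=P(N_{t,y}>0)\le1.
\end{equation}

\begin{lemma}\label{L:max}
If $q>1$ and $\Phi_t(q)\le1$ for all $t$, then $\tP(\sup_tY_t>v)\le v^{1-q}$ for $v\ge1$.
\end{lemma}
\begin{pf}
Let $\pi=\tP(\max_{1\le t\le n}Y_t>v)$. Restart the process at the first time $Y$ exceeds $v$, and do this $k$ times. Supermultiplicativity, \eqref{PhiY} and Markov's inequality give
$$\pi^k\le\tP\Big(\max_{1\le t\le kn}Y_t>v^k\Big)\le kn\,v^{k(1-q)}.$$
Take $k$-th roots, let $k\to\infty$, and then let $n\to\infty$.
\end{pf}

\subsection{A lemma on supermultiplicative processes}

The next lemma is used for both phases. Its idea is easiest to see for the spine. By \eqref{PhiY}, $Y_t$ is rarely much smaller than $t^{-d/2}$. Suppose that a short stretch multiplies $Y$ by $u$ with probability $\pi$. Waiting for such a stretch takes a time of order $1/\pi$, and so costs a factor of about $\pi^{d/2}$ at worst. If $u\pi^{d/2}$ is large, there is a net gain, which can then be repeated.

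Let $\omega_1,\omega_2,\dots$ be i.i.d.\ under a probability $\bP$, with natural filtration $(\mathcal G_n)$. Let $Y_{m,n}=F_{n-m}(\omega_{m+1},\dots,\omega_n)\in(0,\infty)$ satisfy $Y_{n,n}=1$ and $Y_{l,n}\ge Y_{l,m}Y_{m,n}$ for $l\le m\le n$. Write $Y_n=Y_{0,n}$.

\begin{lemma}\label{L:key}
Let $\gamma>0$ and let $1\le R_0\le R_1\le\cdots$ be an adapted process. Suppose that:
\begin{description}
\item[(H1)] $\sum_{n\ge0}\bP[(R_nY_n)^{-1}]<\infty$, and $\bP[Y_1^{-\eps_0}]<\infty$ for some $\eps_0>0$;
\item[(H2)] $\bP[\ln R_\sigma]\le(1+\frac1\gamma)\ln\bP[\sigma]+C$ for all integrable stopping times $\sigma\ge1$;
\item[(H3)] $\bP[Y_k^\gamma]>1$ for some $k$.
\end{description}
Then, for every sufficiently small $\eps>0$, $\bP[Y_n^{-\eps}]$ decays exponentially in $n$.
\end{lemma}
\begin{pf}
By (H3), there is a $\mathcal G_k$-measurable $Y'$ with $0\le Y'\le Y_k$ and $\lambda=\bP[(Y')^\gamma]>1$ that takes finitely many values, say $J$. For $j\in\N^*$, the product of $j$ successive copies of $Y'$ is a lower bound for $Y_{jk}$. This product takes at most $(j+1)^J$ values and has $\gamma$-th moment $\lambda^j$. Hence there is $u>0$ such that, with $n=jk$ and $\pi=\bP(Y_n\ge u)$,
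\begin{equation}\label{upi}
u^\gamma\pi\ge\lambda^j(j+1)^{-J}.
\end{equation}
Let $\nu$ be the least $i\ge0$ such that $Y_{in,(i+1)n}\ge u$. Then $\sigma=(\nu+1)n$ is a stopping time with mean $n/\pi$. The event $\{\nu=i\}$ is contained in $\{Y_{in,(i+1)n}\ge u\}$, which has probability $\pi$ and is independent of $\mathcal G_{in}$. So, by (H1),
$$\bP[(R_{\nu n}Y_{\nu n})^{-1}]\le\pi\sum_{i\ge0}\bP[(R_{in}Y_{in})^{-1}]\le C\pi,$$
where $C$ does not depend on $j$. Since $Y_\sigma\ge uY_{\nu n}$ and $R_{\nu n}\le R_\sigma$,
$$\ln Y_\sigma\ge\ln u-\ln R_\sigma-\ln\big((R_{\nu n}Y_{\nu n})^{-1}\big).$$
The right-hand side has an integrable negative part. By (H2) and Jensen's inequality,
$$\bP[\ln Y_\sigma]\ge\ln u-\Big(1+\frac1\gamma\Big)\ln\frac n\pi-\ln\pi-C
=\frac1\gamma\ln(u^\gamma\pi)-\Big(1+\frac1\gamma\Big)\ln(jk)-C.$$
By \eqref{upi}, we can fix $j$ so large that this is positive.

Iterating $\sigma$ gives times $0=\sigma_0<\sigma_1<\cdots$ such that the pairs $(\sigma_{i+1}-\sigma_i,Y_{\sigma_i,\sigma_{i+1}})$ are i.i.d. By the law of large numbers and supermultiplicativity,
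\begin{equation}\label{limsup}
\limsup_{m\to\infty}m^{-1}\ln Y_m>0\quad\text{a.s.}
\end{equation}
By (H1), $\bP[Y_m^{-\eps_0}]\le\bP[Y_1^{-\eps_0}]^m<\infty$, so each $\ln Y_m$ has an integrable negative part. Suppose that $\bP[\ln Y_m]\le0$ for all $m$. Then Kingman's theorem \cite{Kin73} would give $m^{-1}\ln Y_m\to\sup_lP_l\le0$ a.s., where $P_l=l^{-1}\bP[\ln Y_l]$, contrary to \eqref{limsup}. So $\bP[\ln Y_m]>0$ for some $m$.

As $\eps\searrow0$, $(1-y^{-\eps})/\eps$ increases to $\ln y$. By monotone convergence, $\bP[Y_m^{-\eps}]<1$ for all small $\eps$. The lemma follows, because $n\mapsto\bP[Y_n^{-\eps}]$ is finite and submultiplicative.
\end{pf}

\section{Regular growth phase}\label{S:reg}

We distinguish three cases, according to whether the second moment is subcritical, supercritical or critical.

\subsection{The second moment}\label{S:second}

In this subsection the entries are square integrable. Put
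$$b_z=\sum_ya_ya_{y+z},\qquad \chi_z=\sum_y{\rm cov}(A_{1,0,y},A_{1,z,y}),\qquad S_{t,y}=\sum_xA_{t,x,y},\qquad V={\rm var}(S_{1,0}).$$
Both $b$ and $\chi$ are even, $b$ is a probability, and $\chi$ vanishes off the support of $b$. Their Fourier transforms are
$$\widehat b=|P[\widehat A]|^2\ge0,\qquad \widehat\chi=P[|\widehat A|^2]-\widehat b\ge0,$$
and $\sum_z\chi_z=\widehat\chi(0)=V$. By \eqref{A5}, the support of $b$ generates a lattice $\Lambda$ of rank $d$. Hence $\widehat b<1$ a.e., and $\max_zb^{*n}_z\le Cn^{-d/2}$ for $n\ge1$.

The difference of two paths is governed by the non-negative kernel
\begin{equation}\label{Q}
Q(z,z')=\sum_yP[A_{1,0,y}A_{1,z,y+z'}]=b_{z'-z}+\chi_z\delta_{z',0},
\end{equation}
where the second equality comes from \eqref{A2}. Indeed, $Q^t(0,z)=\sum_yP[N_{t,y}N_{t,y+z}]$. Introduce the power series
$$G_s=\sum_{n\ge0}s^nb^{*n},\qquad H_s=\sum_{n\ge0}s^nQ^n,\qquad k(s)=s(G_s*\chi)(0)=\sum_{n\ge1}k_ns^n.$$
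Here $k_n=(2\pi)^{-d}\int\widehat\chi\,\widehat b^{\,n-1}d\theta$. Therefore $0\le k_n\le Cn^{-d/2}$ and $\sum_nk_n=\kappa$.

Expand $Q^n$ according to the first use of the term $\chi_z\delta_{z',0}$. This gives $H_s(x,z)=G_s(z-x)+s(G_s*\chi)(x)H_s(0,z)$, and hence the identities of formal power series
\begin{equation}\label{H}
H_s(0,z)=\frac{G_s(z)}{1-k(s)},\qquad H_s(x,z)=G_s(z-x)+\frac{s(G_s*\chi)(x)\,G_s(z)}{1-k(s)}.
\end{equation}
If $\kappa\le1$, all these series converge for $0\le s<1$. As special cases,
\begin{equation}\label{gf}
\sum_t\Phi_t(2)s^t=\frac{G_s(0)}{1-k(s)},\qquad \sum_tP[|N_t|^2]s^t=\frac1{(1-s)(1-k(s))}.
\end{equation}
The second formula shows that $\sup_tP[|N_t|^2]=\sum_{m\ge0}\kappa^m$.

\begin{lemma}\label{L:second}
Suppose that the model is not of voter type.
\begin{description}
\item[a)] If $V=0$, then $\kappa<1$. If $V>0$ and $d\le2$, then $\kappa=\infty$.
\item[b)] If $\kappa<1$, then $|N_t|$ and $|M_t|$ are bounded in $L^2$.
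\item[c)] If $\kappa>1$, then $\Phi_t(2)>1$ for some $t$.
\end{description}
\end{lemma}
\begin{pf}
a) If $V=0$, then $|\widehat A|\le S_{1,0}=1$, so the integrand in \eqref{kappa} is at most one. If $\kappa=1$, then $P[|\widehat A(\theta)|^2]=1$ a.e., and Parseval's identity gives $P[\sum_xA_{1,x,0}^2]=1$. Since $\sum_xA_{1,x,0}=1$, the model is then of voter type. If $V>0$, the integrand is at least $c|\theta|^{-2}$ near the origin, which is not integrable for $d\le2$.

b) It remains to treat $M_t$. By \eqref{A4} and time reversal,
\begin{equation}\label{selfdual}
\sum_xP[M_{t,x}^q]=\sum_xP[Z_{0,t}(x,0)^q]=\Phi_t(q)\qquad(q>0).
\end{equation}
This identity needs no second moment. Since $|M_{t+1}|=\sum_xS_{t+1,x}M_{t,x}$, we get $P[|M_t|^2]=1+V\sum_{n<t}\Phi_n(2)$. If $V>0$, then $d\ge3$ by a), so $\sum_n\Phi_n(2)=G_1(0)/(1-\kappa)<\infty$.

c) The series $\sum_mk(s)^m$ diverges for some $s<1$. By \eqref{gf}, $\Phi_t(2)$ is unbounded.
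\end{pf}

\subsection{Regular growth beyond the $L^2$ threshold}

The following result assumes no second moment, and uses \eqref{A2} only through \eqref{I}.

\begin{proposition}\label{P:super}
Let $1<q<2$. Suppose that $\Phi_t(q)\le1$ for all $t$, and that $\Phi_T(2)\in(1,\infty]$ for some $T$. Then $P(\sup_t|N_t|>u)\le Cu^{-q}$ for all $u>0$.
\end{proposition}
\begin{pf}
Fix $v\ge1$. The constants below do not depend on $v$. We remove the particles at sites where the population exceeds $v$. The removed part will be small in $L^1$, and the rest will be controlled in $L^2$.

{\it Step 1: the removed mass.} Put $B_n=Z_{(n-1)T,nT}$ and $\eta_0=\delta_0$, and define
$$\zeta_n=\eta_{n-1}B_n,\qquad \eta_{n,y}=\zeta_{n,y}\one_{\{N_{nT,y}\le v\}},\qquad D_n=|\zeta_n|-|\eta_n|.$$
By induction $\eta_n\le\zeta_n\le N_{nT}$, so $\eta_{n,y}\le v$. We have $P[|\zeta_n|]=P[|\eta_{n-1}|]$, and \eqref{spine} gives $P[|\eta_n|]=\tP(Y_{jT}\le v\text{ for all }j\le n)$. By Lemma \ref{L:max},
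\begin{equation}\label{D}
\sum_{j=1}^nP[D_j]=P[|N_{nT}|-|\eta_n|]\le v^{1-q}.
\end{equation}

{\it Step 2: the remaining mass.} Since $\Phi_T(2)>1$, we can choose $L\ge1$ with
$$\lambda=\sum_yP[B_{1,0,y}(B_{1,0,y}\wedge L)]>1.$$
For $z\ge0$, let
$$f(z)=z(z\wedge Lv),\qquad g(z)=\sum_yP[f(zB_{1,0,y})],$$
and put $\beta_n=\sum_xP[g(\eta_{n,x})]$. For $0\le z\le v$ we have $\lambda z^2\le g(z)\le Lvz$. In particular $\beta_n\le Lv$.

The function $f$ is superadditive, because $f(z)/z$ is non-decreasing. Also $f(\zeta_{n,y})\le\eta_{n,y}^2+Lv(\zeta_{n,y}-\eta_{n,y})$, as one checks separately for removed and retained sites. Therefore
$$\beta_{n-1}=\sum_{x,y}P[f(\eta_{n-1,x}B_{n,x,y})]\le\sum_yP[f(\zeta_{n,y})]\le\lambda^{-1}\beta_n+LvP[D_n].$$
As $(\beta_n)$ is bounded, iteration gives $\beta_{n-1}\le Lv\sum_{i\ge0}\lambda^{-i}P[D_{n+i}]$. Hence, by \eqref{D},
\begin{equation}\label{beta}
\sum_{n\ge0}\beta_n\le Cv^{2-q}.
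\end{equation}

{\it Step 3: decomposition of the martingale.} Let $\xi_{j,x}=\eta_{j-1,x}\sum_yB_{j,x,y}$. Write $\xi_{j,x}=\xi'_{j,x}+\xi''_{j,x}$, where $\xi'_{j,x}=\xi_{j,x}\one_{\{\xi_{j,x}\le Lv\}}$. Then $(\xi'_{j,x})^2+Lv\xi''_{j,x}=f(\xi_{j,x})$. A row of $B_j$ has at most $J=(2rT+1)^d$ non-zero entries, and $f(z_1+\dots+z_J)\le J^2\sum_if(z_i)$. So \eqref{beta} gives
\begin{equation}\label{xi}
\sum_{j,x}P\big[(\xi'_{j,x})^2+Lv\xi''_{j,x}\big]\le J^2\sum_{n\ge0}\beta_n\le Cv^{2-q}.
\end{equation}
Define
$$U'_n=\sum_{j\le n}\sum_x\big(\xi'_{j,x}-P[\xi'_{j,x}\,|\,\cF_{(j-1)T}]\big),$$
and define $U''_n$ in the same way from $\xi''$. Two terms of $U_n'$ are orthogonal if their times differ. By \eqref{I}, they are also orthogonal if their sites are more than $2rT$ apart. Thus \eqref{xi} implies $P[(U'_n)^2]\le Cv^{2-q}$ and $P[|U''_n|]\le Cv^{1-q}$.

Since $|\zeta_j|-|\eta_{j-1}|=\sum_x(\xi_{j,x}-P[\xi_{j,x}\,|\,\cF_{(j-1)T}])$, we have
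$$|N_{nT}|=1+U'_n+W_n,\qquad W_n=U''_n-\sum_{j\le n}D_j+\big(|N_{nT}|-|\eta_n|\big).$$
By \eqref{D}, $P[|W_n|]\le Cv^{1-q}$. For $t\le nT$ we have $|N_t|=1+P[U'_n|\cF_t]+P[W_n|\cF_t]$. Doob's inequality now yields
$$P\Big(\max_{t\le nT}|N_t|>3v\Big)\le v^{-2}P[(U'_n)^2]+v^{-1}P[|W_n|]\le Cv^{-q}.$$
Let $n\to\infty$.
\end{pf}

\subsection{Regular growth at the $L^2$ threshold}\label{S:crit}

\begin{proposition}\label{P:crit}
Suppose that $d\ge3$, the entries are square integrable, $V>0$ and $\kappa=1$. Then $\sum_t\Phi_t(2-\eps)<\infty$ for all small $\eps>0$.
\end{proposition}

We derive this from Lemma \ref{L:key}. Hypothesis (H3) will come from the next lemma, which is proved in Section \ref{S:third}.

\begin{lemma}\label{L:third}
Under the assumptions of Proposition \ref{P:crit}, $\Phi_t(3)>1$ for some $t$.
\end{lemma}

We first construct a measure with two spines. For this we only assume $d\ge3$ and square integrability. Let $N^{(m)}_{t,y}$ be the sum of $A(\bx)A(\bx')$ over the pairs of paths from $(0,0)$ to $(t,y)$ that meet at exactly $m$ of the times $1,\dots,t$. Then $\sum_{m=0}^tN^{(m)}_{t,y}=N_{t,y}^2$. Put
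$$K(t)=\sum_yP[N^{(1)}_{t,y}],\qquad \ov K=\sum_{t\ge1}K(t).$$
By \eqref{Q}, $Q(z,z')=b_{z'-z}$ for $z'\ne0$, and $\sum_zQ(z,0)=1+V$. Hence
\begin{equation}\label{K}
K(t)\le\sum_zb^{*(t-1)}_zQ(z,0)\le C(1+V)t^{-3/2},
\end{equation}
with $C$ depending only on $b$. In particular $0<\ov K<\infty$.

An {\it excursion} is a list $\omega=(t,\bx,\bx',A_1,\dots,A_t)$, where $\bx,\bx'$ are paths of length $t$ from the origin whose first meeting after time $0$ is at time $t$. We give excursions the law
$$\ov K^{\,-1}A(\bx)A(\bx')\,P(dA_1\cdots dA_t).$$
Under $\bP$, let $\omega_1,\omega_2,\dots$ be i.i.d.\ excursions. Concatenate them, shifting the paths and matrices of each one to the endpoint of the previous one. Let $(\tau_m,\Xi_m)$ be the time and place at which the $m$-th excursion ends, with $(\tau_0,\Xi_0)=(0,0)$. In this subsection we put
$$Y_{m,n}=Z_{\tau_m,\tau_n}(\Xi_m,\Xi_n).$$
This process is of the form considered in Lemma \ref{L:key}. Cutting pairs of paths at their meeting times, we get for every $F\ge0$
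\begin{equation}\label{two}
\ov K^{\,m}\bP[F(Y_m):\tau_m=t]=\sum_yP[N^{(m)}_{t,y}F(N_{t,y}):N_{t,y}>0].
\end{equation}
Consequently, for $\gamma>-2$,
\begin{equation}\label{twoPhi}
\Phi_t(2+\gamma)=\sum_{m=0}^t\ov K^{\,m}\bP[Y_m^\gamma:\tau_m=t].
\end{equation}
The case $\gamma=-1$ shows that $\ov K^{\,m}\bP[Y_m^{-1}:\tau_m=t]\le1$. By H\"older's inequality and \eqref{K}, for $m\ge1$ and $0<\eps<1$,
\begin{equation}\label{dom}
\ov K^{\,m}\bP[Y_m^{-\eps}:\tau_m=t]\le K^{*m}(t)^{1-\eps}\le C_m\,t^{-3(1-\eps)/2}.
\end{equation}
This is summable in $t$ when $\eps<1/3$.

\begin{pf}[Proof of Proposition \ref{P:crit}]
By \eqref{twoPhi}, $\sum_t\Phi_t(2)s^t=\sum_m(\sum_tK(t)s^t)^m$. By \eqref{gf} and $\kappa=1$, this is finite for $s<1$ and infinite for $s=1$. Hence $\ov K=1$. We check the hypotheses of Lemma \ref{L:key}.

By Lemmas \ref{L:third} and \ref{L:Phi} b), there is $\gamma\in(0,1)$ such that $\Phi_t(2+\gamma)>1$ for some $t$. If (H3) failed for this $\gamma$, then \eqref{twoPhi} would give $\Phi_t(2+\gamma)\le t+1$ for all $t$. This would contradict Lemma \ref{L:Phi} a).

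Since $1+1/\gamma>2$, we can choose $\delta>0$ and $\alpha\in(0,1/2)$ with $(1+\delta)/\alpha\le1+1/\gamma$. Let $R_m=(1+\tau_m)^{1+\delta}$. By \eqref{twoPhi},
$$\sum_m\bP[(R_mY_m)^{-1}]=\sum_t(1+t)^{-1-\delta}\Phi_t(1)<\infty.$$
Together with \eqref{dom}, this gives (H1).

By \eqref{K}, $\bP[\tau_1^\alpha]<\infty$. Subadditivity of $z\mapsto z^\alpha$ and Wald's identity give $\bP[(1+\tau_\sigma)^\alpha]\le1+\bP[\sigma]\bP[\tau_1^\alpha]$. Jensen's inequality then gives (H2).

We conclude that, for small $\eps$,
$$\sum_t\Phi_t(2-\eps)=\sum_m\bP[Y_m^{-\eps}]<\infty.$$
\end{pf}

The next lemma turns this into a moment bound. It too uses \eqref{A2} only through \eqref{I}.

\begin{lemma}\label{L:vbe}
If $1<q\le2$ and $\sum_t\Phi_t(q)<\infty$, then $|N_t|$ is bounded in $L^q$.
\end{lemma}
\begin{pf}
We have $|N_t|-1=\sum_{n<t}\sum_xN_{n,x}(\sum_yA_{n+1,x,y}-1)$. Split this sum according to the class of $x$ modulo $(2r+1)\zd$. Within one class, order the terms by time and then by site. By \eqref{I}, they form a martingale difference sequence. For such a sequence, $P[|\sum_i\Delta_i|^q]\le2\sum_iP[|\Delta_i|^q]$ \cite{vBE65}. The row sums are in $L^q$ because $\Phi_1(q)<\infty$. Hence $P[\,||N_t|-1|^q]\le C\sum_n\Phi_n(q)$.
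\end{pf}

\begin{pf}[Proof of Theorem \ref{T:explicit} b) for $N_t$]
By Lemma \ref{L:second} a), $V>0$. Apply Proposition \ref{P:crit} and Lemma \ref{L:vbe}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T:main} a) for $N_t$]
Suppose first that $\Phi_T(2)>1$ for some $T$. Then $1+2/d<2$ by Lemma \ref{L:Phi} b), and Proposition \ref{P:super} applies with $q=1+2/d$.

Otherwise $\Phi_t(2)\le1$ for all $t$. The entries are then square integrable, and $\kappa\le1$ by Lemma \ref{L:second} c). If $\kappa<1$, then $|N_t|$ is bounded in $L^2$. If $\kappa=1$, then $d\ge3$ by Lemma \ref{L:second} a), and $|N_t|$ is bounded in $L^{1+2/d}$ by Theorem \ref{T:explicit} b). In both cases Doob's inequality gives the tail bound.

The tail bound makes $\sup_t|N_t|$ integrable, so the growth is regular.
\end{pf}

\subsection{Proof of Lemma \ref{L:third}}\label{S:third}

Suppose that $\Phi_t(3)\le1$ for all $t$. We return to the single spine of Section \ref{S:basic}, for which $\Phi_t(3)=\tP[Y_t^2]$. We bound this from below by Bessel's inequality, testing $Y_t$ against column sums at a fixed displacement $w$ from the spine.

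{\it Step 1: the choice of $w$.} Put
$$\psi_{t,y}=\frac{S_{t,y}-1}{\sqrt V},\qquad \varphi_j=P[A_{1,0,j}\psi_{1,j}],\qquad \mu_j=\sum_ya_y\varphi_{y+j}.$$
Then $\mu$ vanishes off the support of $b$, and $\sum_j\mu_j=\sum_j\varphi_j=P[S_{1,0}\psi_{1,0}]=\sqrt V$.

Let $G=G_1$. This is the Green function of a symmetric, finite-range, irreducible walk on $\Lambda$. By \cite[Theorem 4.3.1]{LL10}, $G(x)\sim c\|x\|^{2-d}$ as $x\to\infty$ in $\Lambda$, for a suitable Euclidean norm. Hence $(G*\chi)(x)/G(x)\to V$ and $(G*\mu)(x)/G(x)\to\sqrt V$. We fix $w\in\Lambda\setminus\{0\}$ such that
\begin{equation}\label{w}
(G*\chi)(w)>0,\qquad (G*\mu)(w)>0.
\end{equation}

{\it Step 2: Bessel's inequality.} Let $\Psi_t=\psi_{t,X_t+w}$, which is a function of $\omega_t$. The measure $\tP$ biases only the column $X_t$ of $A_t$, and $w\ne0$. So the $\Psi_t$ are i.i.d.\ under $\tP$, with mean zero and variance one. Their products over finite sets of times are therefore orthonormal.

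Inserting a factor $\Psi$ changes the kernel \eqref{Q} into
$$\sum_yP[A_{1,0,y}A_{1,z,y+z'}\psi_{1,y+w}]=\mu_{w-z}\,\delta_{z',w}.$$
Indeed, for $z'\ne w$ the centered variable $\psi_{1,y+w}$ is independent of the other two factors. For $z'=w$, the summand equals $a_y\varphi_{y+w-z}$.

Put $\ell_j(x)=\sum_zQ^{j-1}(x,z)\mu_{w-z}$ for $j\ge1$. Use \eqref{spine}, and expand $Y_t$ as a sum over a second path. For $1\le t_1<\dots<t_n\le t$ we obtain
$$\tP[Y_t\Psi_{t_1}\cdots\Psi_{t_n}]=\ell_{t_1}(0)\prod_{i=2}^n\ell_{t_i-t_{i-1}}(w)\cdot Q^{t-t_n}(w,0).$$
By Bessel's inequality, for $0<s<1$,
\begin{equation}\label{bessel}
\frac1{1-s}\ge\sum_t\Phi_t(3)s^t\ge\Big(\sum_{j\ge1}\ell_j(0)^2s^j\Big)\sum_{n\ge0}\Big(\sum_{j\ge1}\ell_j(w)^2s^j\Big)^n\Big(\sum_{j\ge0}Q^j(w,0)^2s^j\Big).
\end{equation}

{\it Step 3: divergence.} Since $\sum_nk_n=1$ and $0\le k_n\le Cn^{-3/2}$, we have
$$0<1-k(s)\le C\sqrt{1-s}.$$
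By \eqref{H}, $(1-k(s))H_s(x,z)\to(G*\chi)(x)G(z)$ as $s\nearrow1$. Also $(G*\chi)(0)=\kappa=1$.

Let $(x_j)$ be one of the three sequences $\ell_j(0)$, $\ell_j(w)$ and $Q^j(w,0)$. Then $(1-k(s))\sum_jx_js^j$ converges, respectively, to
$$(G*\mu)(w),\qquad (G*\chi)(w)\,(G*\mu)(w),\qquad (G*\chi)(w)\,G(0).$$
These limits are positive by \eqref{w}. Thus $\liminf_{s\nearrow1}\sqrt{1-s}\sum_jx_js^j>0$. For a square summable sequence this limit would be zero, by the Cauchy--Schwarz inequality. So none of the three sequences is square summable.

In particular $\sum_j\ell_j(w)^2s^j>1$ for some $s<1$, and the first and last factors in \eqref{bessel} are positive. The right-hand side of \eqref{bessel} is then infinite, a contradiction.\hfill$\Box$

\section{Slow growth phase}\label{S:slow}

\subsection{Slow growth in any dimension}\label{S:any}

The following proof uses no independence in space.

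\begin{pf}[Proof of Theorem \ref{T:main} b) for $N_t$]
We apply Lemma \ref{L:key} to the single spine, with $\bP=\tP$. By Lemma \ref{L:Phi} b) and \eqref{PhiY}, (H3) holds for some $\gamma\in(0,2/d)$. Choose $\delta>0$ with
$$1+\delta+\frac{d+\delta}2\le1+\frac1\gamma.$$
Let ${\bf m}=\sum_yya_y$ be the drift of $X$, and put
$$R_t=(1+t)^{1+\delta}\Big(1+\max_{s\le t}|X_s-s{\bf m}|\Big)^{d+\delta}.$$
By \eqref{PhiY}, $\tP[Y_1^{-1}]\le(2r+1)^d$, and
$$\tP[(R_tY_t)^{-1}]\le(1+t)^{-1-\delta}\sum_y(1+|y-t{\bf m}|)^{-d-\delta}\le C(1+t)^{-1-\delta}.$$
This proves (H1).

For an integrable stopping time $\sigma\ge1$, Doob's inequality and Wald's identity give $\tP[\max_{s\le\sigma}|X_s-s{\bf m}|^2]\le C\tP[\sigma]$. By Jensen's inequality,
$$\tP[\ln R_\sigma]\le\Big(1+\delta+\frac{d+\delta}2\Big)\ln\tP[\sigma]+C,$$
which proves (H2).

Lemma \ref{L:key} now shows that, for all small $\eps>0$,
$$P[|N_t|^{1-\eps}]\le\Phi_t(1-\eps)=\tP[Y_t^{-\eps}]\le Ce^{-ct}.$$
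Given $h\in(0,1)$, take $\eps\le1-h$ and use Jensen's inequality. The almost sure statement follows from Markov's inequality and the Borel--Cantelli lemma.
\end{pf}

\subsection{Dimensions one and two}

\begin{pf}[Proof of Theorem \ref{T:explicit} a)]
If the column sums are constant, they equal one. Then $N_{t,y}\le1$ by induction, so $\Phi_t(1+2/d)\le\Phi_t(1)=1$.

If they are not constant, then either $\Phi_1(2)=\infty$, or Lemma \ref{L:second} a) and c) apply. In both cases $\Phi_t(2)>1$ for some $t$. Since $1+2/d\ge2$, also $\Phi_t(1+2/d)>1$. In each case Theorem \ref{T:main} gives the conclusion.
\end{pf}

\subsection{The voter type}

The next lemma shows that models of voter type satisfy neither conclusion of Theorem \ref{T:main}, so their exclusion is necessary.

\begin{lemma}\label{L:voter}
For a model of voter type, $\Phi_t(q)=1$ and $|M_t|=1$ for all $t$ and $q$. Almost surely, $N_t=0$ for all large $t$. However, $P[|N_t|^h]\ge(2rt+1)^{-d(1-h)}$ for $h\in(0,1)$.
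\end{lemma}
\begin{pf}
The column sums equal one and $N_{t,y}\in\{0,1\}$. This gives the first two claims. It also gives the last one, since $P[|N_t|]=1$ and $|N_t|\le(2rt+1)^d$.

Given $\cF_t$, the $N_{t+1,y}$ are independent Bernoulli variables with parameters $(N_t*a)_y$. On $\{N_t\ne0\}$, let $x$ and $j$ be the lexicographically largest points in the supports of $N_t$ and $a$. The parameter at $x+j$ is $a_j$, which lies in $(0,1)$ by \eqref{A5}. So on this event
$$P(|N_{t+1}|\ne|N_t|\,|\,\cF_t)\ge a_j\wedge(1-a_j).$$
The integer-valued martingale $|N_t|$ is eventually constant. By the conditional Borel--Cantelli lemma, it must eventually be zero.
\end{pf}

\section{Dual processes and oriented percolation}\label{S:dual}

\subsection{Dual processes and invariant measures}

\begin{pf}[Proof of Theorems \ref{T:main} and \ref{T:explicit} b) for $M_t$]
The dual process is the evolution driven by the transposed matrices. These satisfy all our assumptions except possibly \eqref{A2}. They also satisfy \eqref{I}, for the same reason as before. By \eqref{selfdual}, they have the same functions $\Phi_t$ as the original matrices.

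Hence Section \ref{S:any}, Proposition \ref{P:super} and Lemma \ref{L:vbe} apply to $M_t$. The conclusion of Proposition \ref{P:crit} concerns only $\Phi_t$, and Lemma \ref{L:second} b) already covers $M_t$. The proofs at the end of Section \ref{S:crit} can therefore be repeated for $M_t$.
\end{pf}

In particular, outside the voter type, a process and its dual are always in the same phase. This lets us decide when non-trivial equilibria exist. Regard $(\ov N_t)$ as a Markov chain on $[0,\infty)^{\zd}$, and call the mean of the coordinate at the origin the {\it density} of a shift-invariant law.

\begin{corollary}
Assume \eqref{A1}--\eqref{A5} and square integrability. If $\Phi_t(1+2/d)\le1$ for all $t$, the chain has a shift-invariant stationary law of every finite density. Otherwise, its only shift-invariant stationary law of finite density is the point mass at the zero configuration.
\end{corollary}
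\begin{pf}
By \cite[Theorem 4.1.3]{Yos08}, the first conclusion holds when the dual growth is regular, and the second when it is slow. Apply Theorem \ref{T:main}, or Lemma \ref{L:voter} for the voter type.
\end{pf}

\noindent{\bf Remark:} Suppose that \eqref{A2} is weakened to finite-range dependence of the columns. The proofs above still give Theorem \ref{T:main} b). They also give a), except when $\Phi_t(2)\le1$ for all $t$ and $\sum_t\Phi_t(2)=\infty$. We have not classified this borderline case for dependent columns.

\subsection{Proof of Theorem \ref{T:op}}

Neither model is of voter type, and $b$ does not depend on $p$. One computes $\chi=\frac{1-p}pb$ for OSP and $\chi=\frac{1-p}{2dp}\delta_0$ for OBP. So $\kappa$ is a finite positive multiple of $(1-p)/p$, and $p_2$ is the value at which $\kappa=1$.

{\it The threshold.} For $p<p'$, the configuration at $p$ can be obtained from the one at $p'$ by independent thinning. Given the latter, the conditional mean of $\ov N_{t,y}$ at $p$ is $\ov N_{t,y}$ at $p'$. By Jensen's inequality, $\Phi_t(1+2/d)$ is non-increasing in $p$. It is also continuous in $p$, since it involves finitely many Bernoulli variables. Moreover, $\Phi_1(1+2/d)=(2dp)^{-2/d}$, and at $p=1$ we have $\Phi_t(1+2/d)\le1$ for all $t$. Hence
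$$\{p\in(0,1]\;;\;\Phi_t(1+2/d)\le1\text{ for all }t\}=[\preg,1]$$
for some $\preg\ge1/(2d)$. Statements a) and b) follow from Theorem \ref{T:main}.

{\it Proof that $p_c<\preg$.} At $\preg$ the growth is regular, so an infinite open path from the origin exists with positive probability. By the theorem of Bezuidenhout and Grimmett \cite{BG90} (see also \cite{BGr94}), oriented percolation a.s.\ has no infinite open path at $p_c$. Hence $\preg>p_c$.

{\it Proof that $\preg<p_2$.} With the two spines of Section \ref{S:crit}, put $\rho_m=\ov K^{\,m}\bP[Y_m^{-\eps}]$. For every $p$, this sequence is submultiplicative, and $\sum_t\Phi_t(2-\eps)=\sum_m\rho_m$ by \eqref{twoPhi}. At $p=p_2$, Proposition \ref{P:crit} provides $\eps\in(0,1/3)$ and $m\ge1$ with $\rho_m<1$.

By \eqref{two}, $\rho_m$ is a sum over $t$ of continuous functions of $p$. By \eqref{K} and \eqref{dom}, this sum converges uniformly for $p\in[p_2/2,1]$. So $\rho_m<1$ at some $p<p_2$. At that $p$, $\sum_t\Phi_t(2-\eps)<\infty$, and the growth is regular by Lemma \ref{L:vbe}. Hence $\preg<p_2$.\hfill$\Box$

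\end{document}
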